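# Strong convergence of random matrix blocks at the Tracy–Widom scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lenczewski proved that the blocks of a Gaussian Hermitian matrix converge in moments to symmetrized matricially free Gaussian operators. For blocks of comparable sizes, we show that the norm of every noncommutative polynomial in the blocks exceeds its Fock-space value by at most $O((\log n/n)^{2/3})$ with high probability. The exponent $2/3$ is optimal. The best previous exponent for general polynomials was $1/2$, even for GUE matrices. Our theorem allows non-Gaussian entries, sparse variance profiles and matrix coefficients of subexponential dimension. For entries bounded by $R$, it gives strong convergence under the optimal condition $R^2\log n\to0$. We also prove norm convergence for random pseudomatrices.

## 1. Introduction

### 1.1 Previous results

Lenczewski [L1, Theorem 9.1] considered Gaussian Hermitian matrices whose variances are constant on blocks. He showed that expected traces of products of symmetric blocks converge to the moments of operators $\widehat\omega_{p,q}$ on a Fock space. He proved a parallel theorem for pseudomatrices [L1, Theorem 7.1], and later treated several matrices and blocks of vanishing relative size [L2]. An operator-valued description of such limits is due to Shlyakhtenko [S1].

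Convergence of the norms of all polynomials is called *strong convergence*. It was proved for GUE matrices by Haagerup and Thorbjørnsen [HT] and for Wigner matrices by Anderson [An]. Male [Ma] and Belinschi–Capitaine [BC] added deterministic matrices, which covers dense blocks. The best quantitative results known to me are the following.

**Rates.** For independent GUE, GOE or GSE matrices $G$, a free semicircular family $s$, and coefficients of dimension at most $e^{cn\delta^2}$, Chen, Garza-Vargas and van Handel [CGH, Theorem 1.1] proved
$$\mathbb P\big(\|P(G)\|\ge(1+\delta)\|P(s)\|\big)\le \frac{n}{c\delta}\,e^{-cn\delta^2}.$$
This gives the rate $(\log n/n)^{1/2}$. Parraud [Pa] had obtained a similar rate for GUE matrices with scalar coefficients. The expected rate $n^{-2/3}$ is left open in [CGH, §1.3.2]. Bounds on that scale are known for a single matrix, including inhomogeneous ones [FS, BH2], and for quadratic polynomials in Wigner matrices [FKN].

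**Sparse matrices.** Let $R$ denote the size of the entries. Strong convergence is known when $R^2\log^3n\to0$ for Gaussian entries [BBH, JLNP], and when $R^2\log^4n\to0$ for bounded entries [BH1]. For the norm of one matrix, the sharp condition is $R^2\log n\to0$ [BaH, ASTY].

Bandeira, Kunisky, Nizić-Nikolac, Pesenti and Wang [BKNPW] recently sharpened the Khintchine-type inequalities of [BBH] by restricting Fock-space operators to subspaces of low degree. Section 3 starts from the same idea. I have seen only an abstract of that paper, and I claim no priority for the qualitative Gaussian case of Corollary 3.

### 1.2 Setting

Partition $[n]$ into nonempty sets $I_1,\dots,I_r$, with coordinate projections $D_1,\dots,D_r$. Let $Y^1,\dots,Y^m$ be Hermitian $n\times n$ matrices. Their entries $Y^u_{xy}$, for $x\le y$ and $u\le m$, are independent and centred, with all moments finite. We assume:

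**(H1)** For every entry $\xi$, every $j\ge0$, and every polynomial $\varphi$ of degree at most $j$ in $\xi,\bar\xi$,
$$\|\xi\varphi\|_{L^2}\le R\sqrt{j+1}\,\|\varphi\|_{L^2}.$$

This holds if $|\xi|\le R$. By the Hermite recursion, it also holds for any real or complex Gaussian with $8\,\mathbb E|\xi|^2\le R^2$. The distributions need not be symmetric or identical.

An *arrow* is a triple $\alpha=(p,q,u)\in[r]^2\times[m]$. It has head $h(\alpha)=p$, tail $t(\alpha)=q$, reverse $\bar\alpha=(q,p,u)$ and block $Y_\alpha=D_pY^uD_q$. Fix a set $\mathcal A$ of arrows, closed under reversal, such that $Y_\alpha=0$ for $\alpha\notin\mathcal A$. All arrows below belong to $\mathcal A$. Fix weights $b_\alpha\in[0,1]$ and $\theta\in[0,1]$, and assume:

**(H2)** For $\alpha=(p,q,u)$ and every $y\in I_q$,
$$\Big|\sum_{x\in I_p}\mathbb E|Y^u_{xy}|^2-b_\alpha\Big|\le\theta .$$

We call the model *balanced* if $b_\alpha\ge b_0>0$ for all $\alpha\in\mathcal A$.

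A *path* is a word $w=\alpha_1\cdots\alpha_j$ with $t(\alpha_i)=h(\alpha_{i+1})$. Its head is $h(\alpha_1)$ and its tail is $t(\alpha_j)$. There is also a path $\Omega_q$ of length zero at each $q$. Let $\mathcal F_q$ have as orthonormal basis the paths with tail $q$ whose arrows all have positive weight. On $\mathcal F=\bigoplus_q\mathcal F_q$ define
$$\wp_\alpha w=\mathbf 1_{h(w)=t(\alpha)}\sqrt{b_\alpha}\;\alpha w,\qquad s_\alpha=\wp_\alpha+\wp_{\bar\alpha}^*,\qquad \Psi_q=\langle\Omega_q,\,\cdot\;\Omega_q\rangle .$$
Inner products are antilinear in the first variable. Let $\Delta_p$ project onto the paths with head $p$.

The $\wp_\alpha$ are Lenczewski's matricially free creation operators. For one matrix, $\widehat\omega_{p,p}=s_{pp}$, and $\widehat\omega_{p,q}=s_{pq}+s_{qp}$ for $p\ne q$. His model has variances $u_{pq}/n$. After scaling, it satisfies our assumptions with $R^2=O(1/n)$, $b_{pq}=|I_p|u_{pq}/n$ and $\theta=0$. One may instead use the limiting weights, with $\theta\to0$. When $r=1$ and all weights are $1$, the $s_\alpha$ form a free semicircular family.

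A *polynomial* is a formal sum $P=\sum_{|w|\le d}a_w\otimes w$ with $M\times M$ matrix coefficients, where $d\ge1$. Put $|P|=\sum_w\|a_w\|$. To evaluate $P(Y)$, substitute $w(Y)=Y_{\alpha_1}\cdots Y_{\alpha_j}$ and $\Omega_q(Y)=D_q$. Define $P(s)$ in the same way from $s_\alpha$ and $\Delta_q$. Every polynomial in the matrices, their blocks and the $D_q$ has this form. We call $P$ self-adjoint if $a_{\bar w}=a_w^*$, where $\bar w$ is the reversed path.

Positive constants $C,c$ depend only on $r,m,d$, and also on $b_0$ in statements about balanced models.

### 1.3 Results

**Theorem 1.** Assume (H1) and (H2). Let $0<\delta\le1$, and let $P$ be self-adjoint with $|P|\le1$.

**(a)** If the model is balanced and $\theta\le c\delta$, then
$$\mathbb P\big(\max\operatorname{sp}P(Y)\ge\max\operatorname{sp}P(s)+\delta\big)\le CnM\,e^{-c\delta^{3/2}/R^2}.$$
Under the same assumptions, if $(\lambda_1,\lambda_2)$ is a bounded component of $\mathbb R\setminus\operatorname{sp}P(s)$, of length $\kappa$, then
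$$\mathbb P\big(\operatorname{sp}P(Y)\cap[\lambda_1+\delta,\lambda_2-\delta]\ne\emptyset\big)\le CnM\,e^{-c\sqrt\kappa\,\delta^{3/2}/R^2}.$$

**(b)** For arbitrary weights, if $\theta\le c\delta^2$, then
$$\mathbb P\big(\operatorname{sp}P(Y)\not\subset\operatorname{sp}P(s)+(-\delta,\delta)\big)\le C\delta^{-1}nM\,e^{-c\delta^3/R^2}.$$

**(c)** For arbitrary weights, if $\theta\le c\delta$, $|w|\le d$, and $z$ is a deterministic unit vector supported in $I_q$, then
$$\mathbb P\big(|\langle z,w(Y)z\rangle-\Psi_q(w(s))|\ge\delta\big)\le Ce^{-c\delta^2/R^2}.$$
The same bound holds for the normalized partial trace over $I_q$.

**Corollary 2 (rate).** In a balanced model with $\theta\le c\delta$ and $0<\delta\le1$, every nonzero polynomial satisfies
$$\mathbb P\big(\|P(Y)\|\ge(1+\delta)\|P(s)\|\big)\le CnM\,e^{-c\delta^{3/2}/R^2}.$$
In particular, if $R^2,\theta=O(1/n)$ and $M=n^{O(1)}$, then with probability at least $1-n^{-10}$ for large $n$,
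$$\|P(Y)\|\le\Big(1+O\big((\log n/n)^{2/3}\big)\Big)\|P(s)\|.$$

This applies to GUE and GOE matrices, Wigner matrices with bounded entries, and Lenczewski's model with blocks of comparable sizes. For GUE and GOE it replaces $\delta^2$ by $\delta^{3/2}$ in [CGH], and gives the rate expected there up to the logarithm.

**Corollary 3 (threshold).** Fix $r,m,d,\mathcal A$ and arbitrary weights. Consider models with $\theta_n\to0$, and self-adjoint polynomials $P_n$ with $|P_n|\le1$ and coefficient dimension $M_n$. If
$$R_n^2\log(nM_n)\to0,$$
then the Hausdorff distance between $\operatorname{sp}P_n(Y)$ and $\operatorname{sp}P_n(s)$ tends to zero almost surely. Without self-adjointness, $\|P_n(Y)\|-\|P_n(s)\|\to0$ almost surely.

For example, independent centred and normalized adjacency matrices of $G(n,p)$ are strongly asymptotically free when $np(1-p)\gg\log n$. So are periodic band matrices with random signs and bandwidth $\gg\log n$. For dense Wigner matrices with bounded entries, one may take $M_n=e^{o(n)}$.

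### 1.4 Sharpness and scope

For a normalized GUE matrix of size $W\ge2$ and $0<\delta\le1$, Ledoux and Rider [LR] proved
$$\mathbb P\big(\lambda_{\max}\ge2(1+\delta)\big)\ge C^{-1}e^{-CW\delta^{3/2}}.$$
Thus the exponent $3/2$ is optimal.

Now take $r=1$, and let $Y$ be a direct sum of $n/W$ independent such matrices, where $\log n\le W\le\sqrt n$. Then $R^2=8/W$ and
$$\mathbb P\big(\|Y\|<2(1+\delta)\big)\le\exp\big(-C^{-1}(n/W)e^{-CW\delta^{3/2}}\big).$$
This tends to zero for $\delta=c(\log n/W)^{2/3}$. So the rate $(R^2\log n)^{2/3}$ is attained in our class, including its logarithm. Taking $W\sim A\log n$ with $A$ large shows that $R^2\log n\to0$ cannot be replaced by any fixed positive upper bound. Compare [ASTY].

The quantitative spectral bounds are one-sided, as in [CGH]. The reverse inclusion is proved here without a rate. I do not claim that the exponent in (b) is optimal.

### 1.5 Method

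Multiplication by $Y_\alpha$ splits into creation, annihilation and neutral parts. On polynomials of degree $k$ in the entries, the creation parts satisfy the relations of the $\wp_\alpha$ up to $O(kR^2)$. Polar decomposition makes those relations exact. The neutral part has the larger size $R\sqrt k$, but Lemma 6 absorbs it into the creation parts, with error $O(kR^2)$. Chebyshev polynomials of degree about $\delta/R^2$ then give (a).

Toeplitz relations are used to prove strong convergence in other settings in [GK, S2]. For the use of Chebyshev polynomials at spectral edges, see [FS].

## 2. Three operator lemmas

Let $\mathcal K$ be a separable Hilbert space with projections $D_1,\dots,D_r$ summing to $1$. A *family* consists of bounded operators $L_\alpha=D_{h(\alpha)}L_\alpha D_{t(\alpha)}$. Its *defect* is
$$\max_{\alpha,\beta}\big\|L_\beta^*L_\alpha-\mathbf 1_{\alpha=\beta}\,b_\alpha D_{t(\alpha)}\big\|.$$
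A family of defect zero is *exact*.

The first lemma is the standard universal property of Toeplitz algebras [Pi]. We include a proof.

**Lemma 4.** For an exact family $\ell$, there is a unital $*$-homomorphism on $C^*(\wp,\Delta)$ sending $\wp_\alpha$ to $\ell_\alpha$ and $\Delta_q$ to $D_q$. It is injective if each $D_q\mathcal K$ contains a unit vector killed by every $\ell_\alpha^*$.

*Proof.* Arrows of weight zero give zero operators and can be ignored. Let $S$ be the unilateral shift, and put $V_\alpha=b_\alpha^{-1/2}\ell_\alpha\otimes S$. These are partial isometries with orthogonal ranges. The projection $E=1-\sum V_\alpha V_\alpha^*$ commutes with each $D_q\otimes1$. Iteration gives
$$1=\sum_{|w|<j}V_wEV_w^*+\sum_{|w|=j}V_wV_w^*.$$
The last sum is at most $1\otimes S^jS^{*j}$, so it tends strongly to zero.

Choose an orthonormal basis of the range of $(D_q\otimes 1)E$ for each $q$. As $z$ runs through these bases, the vectors $V_wz$ with $t(w)=q$ form an orthonormal basis of the whole space. Hence $\ell\otimes S$ is a direct sum of copies of the families $\wp|_{\mathcal F_q}$.

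The unit vectors $j^{-1/2}\mathbf 1_{[j,2j)}$ are asymptotically invariant under $S$ and $S^*$. Therefore every $*$-polynomial $Q$ satisfies
$$\|Q(\ell,D)\|\le\|Q(\ell\otimes S,D\otimes1)\|\le\|Q(\wp,\Delta)\|.$$
This gives the homomorphism. A unit vector in $D_q\mathcal K$ killed by all $\ell_\alpha^*$ generates a reducing copy of $\mathcal F_q$, which proves the last assertion. ∎

**Lemma 5.** Let $L$ have defect at most $\rho$. Suppose that either

1. for each $p$, the orthogonal complement in $D_p\mathcal K$ of the ranges of the $L_\alpha$ is infinite-dimensional, or
2. the weights are balanced and $rm\rho<b_0$.

Then there is an exact family $\ell$ with $\|L_\alpha-\ell_\alpha\|\le C\sqrt\rho$. For balanced weights, $\|L_\alpha-\ell_\alpha\|\le C\rho$.

*Proof.* Fix $p$ and consider the row operator
$$\mathbf L=(L_\alpha)_{h(\alpha)=p}:\ \bigoplus_{h(\alpha)=p}D_{t(\alpha)}\mathcal K\to D_p\mathcal K.$$
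With $B=\operatorname{diag}(b_\alpha)$, we have $\|\mathbf L^*\mathbf L-B\|\le rm\rho$. Either hypothesis lets us write $\mathbf L=V|\mathbf L|$ with $V$ an isometry. Define the row $(\ell_\alpha)$ to be $VB^{1/2}$. Doing this for each $p$ gives an exact family.

The error is $\||\mathbf L|-B^{1/2}\|$. For positive operators, $\|A^{1/2}-B^{1/2}\|\le\|A-B\|^{1/2}$. If $B\ge b_0$, the identity
$$A^{1/2}-B^{1/2}=\int_0^\infty e^{-\tau A^{1/2}}(A-B)e^{-\tau B^{1/2}}\,d\tau$$
gives the bound $\|A-B\|/\sqrt{b_0}$. ∎

**Lemma 6 (absorption).** Let $\ell$ be exact, with balanced weights, and let $\rho\le c$. Suppose that a family $K$ satisfies $K_\alpha^*=K_{\bar\alpha}$ and, for all arrows,
$$\|K_\alpha\|\le\sqrt\rho,\qquad \|\ell_\gamma^*\ell_\beta^*K_\alpha\ell_{\beta'}\ell_{\gamma'}\|\le\rho .$$
Then there is an exact family $\tilde\ell$ with
$$\|\ell_\alpha+\ell_{\bar\alpha}^*+K_\alpha-\tilde\ell_\alpha-\tilde\ell_{\bar\alpha}^*\|\le C\rho.$$

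*Proof.* The operator $J=\sum_{\beta,\gamma}(b_\beta b_\gamma)^{-1}\ell_\beta\ell_\gamma\ell_\gamma^*\ell_\beta^*$ projects onto the sum of the ranges of the $\ell_\beta\ell_\gamma$. It commutes with the $D_q$, and $\|JK_\alpha J\|\le C\rho$. Put
$$G_\alpha=\tfrac12(1-J)K_\alpha(1+J),\qquad F=\sum_\beta b_\beta^{-1}G_\beta\ell_\beta^* .$$
Then $F$ commutes with the $D_q$, and
$$G_\alpha+G_{\bar\alpha}^*=K_\alpha-JK_\alpha J,\qquad F\ell_\alpha=G_\alpha,\qquad \ell_\gamma^*\ell_\beta^*F=0.$$
Define a family by
$$W_\alpha=G_\alpha+\ell_{\bar\alpha}^*F-F^*\ell_\alpha .$$
It satisfies $\|W_\alpha\|\le C\sqrt\rho$ and $W_\alpha+W_{\bar\alpha}^*=K_\alpha-JK_\alpha J$. Moreover,
$$\ell_\beta^*W_\alpha=\ell_\beta^*G_\alpha-G_\beta^*\ell_\alpha=-W_\beta^*\ell_\alpha .$$
The first-order terms therefore cancel:
$$(\ell_\beta+W_\beta)^*(\ell_\alpha+W_\alpha)=\ell_\beta^*\ell_\alpha+W_\beta^*W_\alpha .$$
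So $\ell+W$ has defect at most $C\rho$. Apply case 2 of Lemma 5. ∎

## 3. Creation operators of a random matrix

### 3.1 The grading

A *site* is a pair $e=(u,\{x,y\})$ with $x\le y$. We write $e\in u$, and call $x,y$ its endpoints. Put $\xi_e=Y^u_{xy}$ and $\sigma_e^2=\mathbb E|\xi_e|^2$. Let $Z_e$ agree with $Y^u$ at $(x,y)$ and $(y,x)$ and vanish elsewhere, so that $Y^u=\sum_{e\in u}Z_e$. By (H1), Cauchy–Schwarz and (H2),
$$\sigma_e\le R,\qquad \mathbb E|\xi_e|^4\le2R^2\sigma_e^2,\qquad \mathbb E|\xi_e|^3\le\sqrt2R\sigma_e^2,\qquad \sum_{e\in u,\ e\ni x}\sigma_e^2\le2r. \tag{1}$$

Let $\mathcal P_k\subset L^2$ consist of the polynomials of total degree at most $k$ in the $\xi_e,\bar\xi_e$. Put $\mathcal H_k=\mathbb C^n\otimes\mathcal P_k$, with orthogonal projection $\Pi_k$. The operators below, and their adjoints, act on $\bigcup_k\mathcal H_k$. We write $\|T\|_k$ for the norm of $T$ restricted to $\mathcal H_k$.

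At one site, the space of *degree exactly $j$* is the orthogonal complement of the polynomials of degree at most $j-1$ in those of degree at most $j$. By independence, $\mathcal P_k$ is the orthogonal sum of the tensor products of these spaces over degrees $(j_e)$ with $\sum j_e\le k$.

Let $\mathbb E_e$ be expectation in $\xi_e$, and put $Q_e=1-\mathbb E_e$. For $f\in\mathcal H_k$,
$$\sum_e\|Q_ef\|^2\le k\|f\|^2,\qquad \sum_e\|\xi_eQ_ef\|^2\le6R^2k\|f\|^2. \tag{2}$$
To see this, let $f_{e,j}$ be the component of $f$ of degree $j$ at $e$. Then $\sum_{e,j}j\|f_{e,j}\|^2\le k\|f\|^2$, which gives the first bound. Both $\xi_e$ and its adjoint $\bar\xi_e$ raise the degree by at most one. Hence $\xi_ef_{e,j}$ has components only in degrees $j-1,j,j+1$ at $e$. By (H1),
$$\|\xi_eQ_ef\|^2\le3\sum_{j\ge1}R^2(j+1)\|f_{e,j}\|^2,$$
which gives the second bound.

Define
$$L^u=\sum_{e\in u}Z_e\mathbb E_e,\qquad N^u=\sum_{e\in u}Q_eZ_eQ_e .$$
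For $\alpha=(p,q,u)$, put $L_\alpha=D_pL^uD_q$ and $N_\alpha=D_pN^uD_q$. Since $\mathbb E_eZ_e\mathbb E_e=0$,
$$Y_\alpha=L_\alpha+L_{\bar\alpha}^*+N_\alpha,\qquad N_\alpha^*=N_{\bar\alpha}. \tag{3}$$
The operator $L_\alpha$ raises the total degree by exactly one, and $N_\alpha$ raises it by at most one.

Diagonalize the covariance of $(\operatorname{Re}\xi_e,\operatorname{Im}\xi_e)$. This gives $Z_e=\sum_{i\in e}g_iA_i$, with at most two indices $i$ per site. The $g_i$ are real, centred and orthonormal. The $A_i$ are deterministic and Hermitian, with $\|A_i\|\le R$ and $\|A_i\|_{\rm HS}^2\le2R^2$. The $A_i$ belonging to one matrix $Y^u$, written $i\in u$, are pairwise Hilbert–Schmidt orthogonal.

For $i\in e$, put $c_i^*=g_i\mathbb E_e$. Then $L^u=\sum_{i\in u}A_ic_i^*$. Scalar operators at different sites commute, and
$$c_ic_j^*=\mathbf 1_{i=j}\,\mathbb E_e\quad(i,j\in e),\qquad \sum_{i\in e}c_i^*c_i\le Q_e .$$
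With the Hilbert–Schmidt norm on the first tensor factor, (2) gives
$$\Big\|\sum_{i\in u}\bar A_i\otimes c_if\Big\|^2\le2R^2k\|f\|^2\qquad(f\in\mathcal H_k). \tag{4}$$

For a deterministic matrix $a$, put $\eta_u(a)=\mathbb E[Y^uaY^u]=\sum_{i\in u}A_iaA_i$. Its entries are
$$\eta_u(a)_{yy}=\sum_x\mathbb E|Y^u_{xy}|^2a_{xx},\qquad \eta_u(a)_{xy}=\mathbb E[(Y^u_{xy})^2]\,a_{yx}\quad(x\ne y). \tag{5}$$
Bounding row and column sums gives $\|\eta_u(a)\|\le4r\max_{x,y}|a_{xy}|$.

### 3.2 The estimates

**Lemma 7.** Let $A_j,B_i$ be any deterministic $n\times n$ matrices, and let $f_j,f'_i\in\mathcal H_k$. Let $T=(T_{xy})$ be a matrix of operators on $\bigcup_k\mathcal P_k$, and put $T^{\mathsf t}=(T_{yx})$. Then
$$\Big|\sum_{i,j}\langle B_if_j,TA_jf'_i\rangle\Big|\le\|T^{\mathsf t}\|_k\,\Big\|\sum_j\bar A_j\otimes f_j\Big\|\,\Big\|\sum_i\bar B_i\otimes f'_i\Big\|.$$

*Proof.* For $x',y'\in[n]$, define vectors in $\mathcal H_k$ by
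$$F_{x'y'}(y)=\sum_j\overline{A_j(y,y')}\,f_j(x'),\qquad G_{x'y'}(x)=\sum_i\overline{B_i(x,x')}\,f'_i(y').$$
Expanding in coordinates shows that the sum on the left equals $\sum_{x',y'}\langle F_{x'y'},T^{\mathsf t}G_{x'y'}\rangle$. Apply Cauchy–Schwarz. ∎

**Proposition 8.** Let $k\ge1$ and $\varepsilon=R\sqrt k\le1$.

1. For every deterministic matrix $a$,
$$\|(L^u)^*aL^v-\mathbf 1_{u=v}\,\eta_u(a)\|_k\le C\varepsilon^2\|a\|.$$
2. Both $\|N_\alpha\|_k$ and $\|N_\alpha^{\mathsf t}\|_k$ are at most $\sqrt{12}\,\varepsilon$.
3. For all arrows and all unit vectors $f,f'\in\mathcal H_{k-1}$,
$$|\langle L_\beta L_\gamma f,\;N_\alpha L_{\beta'}L_{\gamma'}f'\rangle|\le C\varepsilon^2.$$

*Proof of 1.* The operator preserves degree, so it suffices to test it on unit vectors $f,f'\in\mathcal H_k$. By the commutation relations, the resulting form is
$$\sum_{i\in u,\,j\in v}\langle A_ic_jf,aA_jc_if'\rangle-\mathbf 1_{u=v}\sum_{e\in u}\Big(\sum_{i\in e}\langle A_iQ_ef,aA_iQ_ef'\rangle+\sum_{i,j\in e}\langle A_ic_jf,aA_jc_if'\rangle\Big).$$
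The first sum is bounded by $2R^2k\|a\|$, by Lemma 7 and (4). The rest is bounded by $CR^2\|a\|\sum_e\|Q_ef\|\|Q_ef'\|$. Now use (2).

Taking $a=D_p$ and using (5) and (H2), we record the consequences
$$\|L_\beta^*L_\alpha-\mathbf 1_{\alpha=\beta}\,b_\alpha D_{t(\alpha)}\|_k\le C\varepsilon^2+\theta,\qquad \|L_\alpha\|_k,\ \|L_\alpha^*\|_k\le C. \tag{6}$$

*Proof of 2.* Put $Z'_e=D_{h(\alpha)}Z_eD_{t(\alpha)}$ if $e$ belongs to the matrix specified by $\alpha$, and $Z'_e=0$ otherwise. Then $N_\alpha=\sum_eT_e$, where $T_e=Q_eZ'_eQ_e$.

For a set $S$ of sites, let $Q_S=\prod_{e\in S}Q_e\prod_{e\notin S}\mathbb E_e$. These orthogonal projections sum to $1$ and preserve $\mathcal H_k$. Also,
$$N_\alpha Q_S=Q_S\Big(\sum_{e\in S}Z'_e\Big)Q_S .$$
The matrix in parentheses has squared Hilbert–Schmidt norm at most $2\sum_{e\in S}|\xi_e|^2$. By (2), $\|N_\alpha Q_Sf\|^2\le12R^2k\|Q_Sf\|^2$. Sum over $S$. The same argument applies after transposing each $Z'_e$.

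*Proof of 3.* Write $T=N_\alpha$. Direct multiplication gives $Z'_eZ_e=|\xi_e|^2B_e$, where $B_e$ is a diagonal $0/1$ matrix supported on the endpoints of $e$. Fix $u,v$ and put
$$\mu_e=\mathbb E[Z_eZ'_eZ_e],\qquad \mu=\mathbf 1_{u=v}\sum_{e\in u}\mu_e .$$
The matrix $\mu_e$ is supported on the same positions as $Z_e$, and its entries are bounded by $\sqrt2R\sigma_e^2$. Thus
$$\max_{x,y}|\mu_{xy}|\le\sqrt2R^3,\qquad \|\mu\|\le CR. \tag{7}$$
We claim that, for unit vectors $f,f'\in\mathcal H_k$,
$$|\langle L^uf,TL^vf'\rangle-\langle f,\mu f'\rangle|\le C\varepsilon^2. \tag{8}$$
Expand $(L^u)^*TL^v=\sum_{i\in u,j\in v}A_ic_iTc_j^*A_j$.

*Different sites.* Suppose $i\in e$, $j\in e'$ and $e\ne e'$. Since $T_ec_i=0$ and $c_j^*T_{e'}=0$,
$$c_iTc_j^*=c_j^*Tc_i+c_iT_{e'}c_j^*+c_iT_ec_j^*. \tag{9}$$

The first term contributes the sum of $\langle A_ic_jf,TA_jc_if'\rangle$ over pairs at different sites. The unrestricted sum is $O(\varepsilon^3)$ by Lemma 7, (4) and part 2. The pairs at equal sites contribute at most $CR^2\varepsilon\sum_e\|Q_ef\|\|Q_ef'\|=O(\varepsilon^3)$.

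For the second term, put $d_e^*=(|\xi_e|^2-\sigma_e^2)\mathbb E_e$. Then
$$\sum_{j\in e'}T_{e'}c_j^*A_j=Q_{e'}Z'_{e'}Z_{e'}\mathbb E_{e'}=B_{e'}d_{e'}^* .$$
The contribution is therefore
$$\sum_{e'\in v}\ \sum_{i\in u,\ i\notin e'}\langle A_id_{e'}f,\,B_{e'}c_if'\rangle .$$
By (1), $\|d_ef\|\le\sqrt2R\sigma_e\|Q_ef\|$. Cauchy–Schwarz, (1) and (2) give
$$\Big\|\sum_{e\in v}B_e\otimes d_ef\Big\|^2\le\sum_x\Big(\sum_{e\in v,\,e\ni x}\|d_ef\|\Big)^2\le4rR^2\sum_x\sum_{e\ni x}\|Q_ef\|^2\le8r\varepsilon^2 .$$
By Lemma 7 and (4), the sum without the restriction $i\notin e'$ is $O(\varepsilon^2)$. The terms with $i\in e'$ total $O(R^3k)$, by (2).

The contribution of the third term in (9) is the complex conjugate of one of the second kind, with $N_{\bar\alpha}$ in place of $N_\alpha$ and with $(u,f)$ and $(v,f')$ interchanged. It is also $O(\varepsilon^2)$.

*Equal sites.* These occur only if $u=v$. For $i,j\in e$,
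$$c_iTc_j^*=c_iT_ec_j^*+\mathbf 1_{i=j}(T-T_e)\mathbb E_e .$$
The first term gives $\sum_{e\in u}\mu_e\mathbb E_e=\mu-\sum_{e\in u}\mu_eQ_e$. The last sum contributes $O(R^3k)$, by (2).

For the second term, write each $T_{e'}$ as a sum of at most two operators $E_{xy}\otimes Q_{e'}\xi Q_{e'}$. Here $E_{xy}$ is a matrix unit, and $\xi$ is $\xi_{e'}$ or its conjugate. Each such operator contributes $O_{xy}Q_{e'}\xi Q_{e'}$, where
$$O_{xy}=\sum_{e\in u,\ e\ne e'}\mathbb E[Z_eE_{xy}Z_e]\,\mathbb E_e .$$
If $x\ne y$, at most one summand is nonzero. If $x=y$, the site with endpoints $x,x'$ gives $\sigma_e^2E_{x'x'}\mathbb E_e$, and these operators have orthogonal supports. In both cases $\|O_{xy}\|\le R^2$, and $O_{xy}$ commutes with $Q_{e'}$. By (2), the total contribution is at most
$$2R^2\sum_{e'}\|Q_{e'}f\|\,\|\xi_{e'}Q_{e'}f'\|\le CR^3k .$$
Since $R\le1$, this proves (8).

Finally, $D_{h(\beta)}TD_{h(\beta')}$ is either $T$ or zero. By (6) and (8), the inner product in part 3 equals $\langle L_\gamma f,aL_{\gamma'}f'\rangle+O(\varepsilon^2)$, where $a$ is a block of $\mu$ or zero. By part 1, (5) and (7), this is $O(R^3+\varepsilon^2)=O(\varepsilon^2)$. ∎

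### 3.3 A bounded model

**Proposition 9.** Let $k\ge2$ and $\rho=kR^2+\theta\le c$. There is a Hilbert space $\mathcal K\supset\mathcal H_{k+1}$ with projections extending the $D_q$, a family $X$ with $X_\alpha^*=X_{\bar\alpha}$, and an exact family $\ell$, such that
$$X_\alpha=Y_\alpha\ \text{ on }\mathcal H_{k-1},\qquad \|X_\alpha-\ell_\alpha-\ell_{\bar\alpha}^*\|\le C\sqrt\rho .$$
In a balanced model, the last bound can be replaced by $C\rho$.

*Proof.* Let $\mathcal K=\mathcal H_{k+1}\oplus(\mathbb C^n\otimes\ell^2(\mathbb N))$. Choose partial isometries $U_\alpha$ with initial projections $D_{t(\alpha)}(1-\Pi_k)$ and mutually orthogonal ranges in $D_{h(\alpha)}\mathbb C^n\otimes\ell^2(\mathbb N)$. Leave an infinite-dimensional part of each $D_p\mathbb C^n\otimes\ell^2(\mathbb N)$ uncovered. Put
$$L'_\alpha=L_\alpha\Pi_k+\sqrt{b_\alpha}\,U_\alpha,\qquad K_\alpha=\Pi_kN_\alpha\Pi_k,\qquad X_\alpha=L'_\alpha+(L'_{\bar\alpha})^*+K_\alpha .$$
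By (3), $X_\alpha=Y_\alpha$ on $\mathcal H_{k-1}$. By (6), $L'$ has defect at most $C\rho$. Also $\|K_\alpha\|\le C\sqrt\rho$, by Proposition 8(2). Case 1 of Lemma 5 gives an exact family $\ell$ and proves the general assertion.

In the balanced case, $\|L'_\alpha-\ell_\alpha\|\le C\rho$. Since $L$ raises degree by exactly one,
$$\Pi_kL'_\beta L'_\gamma=L_\beta L_\gamma\Pi_{k-2}.$$
Proposition 8(3) therefore gives $\|(L'_\beta L'_\gamma)^*K_\alpha L'_{\beta'}L'_{\gamma'}\|\le C\rho$. The same bound holds with $\ell$ in place of $L'$. Apply Lemma 6 with $C\rho$ in place of $\rho$, and replace $\ell$ by $\tilde\ell$. ∎

## 4. Proofs of the main results

### Theorem 1(a)

Take $k=\lfloor c_1\delta/R^2\rfloor$, with $c_1$ small. If $k<2d$, the asserted bounds exceed $1$ for a suitable $C$. So assume $k\ge2d$.

Take $X,\ell$ from Proposition 9, and put $x_\alpha=\ell_\alpha+\ell_{\bar\alpha}^*$. Lemma 4 gives $\operatorname{sp}P(x)\subset\operatorname{sp}P(s)$. Telescoping each monomial gives $\|P(X)-P(x)\|\le C(kR^2+\theta)\le\delta/2$. Both operators are self-adjoint, so
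$$\operatorname{sp}P(X)\subset\operatorname{sp}P(s)+[-\delta/2,\delta/2]. \tag{10}$$
Also $\|P(s)\|\le2^d$.

Let $\varphi$ be a real polynomial with $d\deg\varphi\le k$. Then $\varphi(P(Y))$ and $\varphi(P(X))$ agree on the constant vectors $\mathbb C^M\otimes\mathcal H_0$. Summing squared norms over an orthonormal basis of that space gives
$$\mathbb E\operatorname{Tr}\varphi(P(Y))^2\le nM\sup_{\operatorname{sp}P(X)}\varphi^2. \tag{11}$$

For the upper edge $\lambda_+=\max\operatorname{sp}P(s)$, put $\kappa=1$ and
$$\psi(\lambda)=1+c_2(\lambda-\lambda_+-\delta/2).$$
For a gap, we may assume $\kappa\ge2\delta$, and we put
$$\psi(\lambda)=1+c_2(\lambda-\lambda_1-\delta/2)(\lambda_2-\delta/2-\lambda).$$
If $c_2$ is small, (10) gives $|\psi|\le1$ on $\operatorname{sp}P(X)$. On the forbidden set, which is $[\lambda_++\delta,\infty)$ or $[\lambda_1+\delta,\lambda_2-\delta]$, we have $\psi\ge1+c_2\kappa\delta/8$.

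Let $j=\lfloor k/(2d)\rfloor$. The Chebyshev polynomial $\mathsf T_j$ satisfies $|\mathsf T_j|\le1$ on $[-1,1]$, and
$$\mathsf T_j(1+\tau)\ge\tfrac12(1+\sqrt{2\tau})^j\qquad(\tau\ge0).$$
Apply (11) with $\varphi=\mathsf T_j\circ\psi$. By Markov's inequality, the probability of an eigenvalue in the forbidden set is at most
$$4nM\,e^{-cj\sqrt{\kappa\delta}}. \tag{12}$$
Since $j\ge c\delta/R^2$, this proves (a). ∎

### Theorem 1(b)

Take $k=\lfloor c_1\delta^2/R^2\rfloor$. Again we may assume $k\ge2d$. The general bound in Proposition 9 gives (10). Hence (12) holds with $j\ge c\delta^2/R^2$. Apply it to both outer edges, using $-P$ for the lower one, and to the at most $C/\delta$ gaps of length at least $2\delta$. ∎

### Theorem 1(c)

Let $\pi=zz^*$. For every unit vector $z'$, Bessel's inequality gives
$$\langle z',\eta_u(\pi)z'\rangle=\sum_{i\in u}|\langle z,A_iz'\rangle|^2\le2R^2 .$$
Let $k=jd$ with $j\ge1$ and $\varepsilon=R\sqrt k\le1$. Proposition 8(1), with $a=\pi$, gives
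$$\|\pi L_\alpha\|_k,\ \|L_\alpha^*\pi\|_k\le C\varepsilon. \tag{13}$$

Expand $\pi w(Y)\pi$ on $\mathcal H_{k-d}$ using (3). Terms containing an $N_\alpha$ are $O(\varepsilon)$. In the others, repeatedly replace $L_\beta^*L_\alpha$ by $\mathbf 1_{\alpha=\beta}b_\alpha D_{t(\alpha)}$. By (6), the total error is $O(\varepsilon^2+\theta)$.

Each remaining word begins with an $L$, ends with an $L^*$, or is a multiple of some $D_p$. By (13), the first two kinds contribute $O(\varepsilon)$. The third kind contributes $\Psi_q(w(s))\pi$, because the same reduction, without errors, computes $\Psi_q(w(s))$.

Consequently, the random variable $\zeta=\langle z,w(Y)z\rangle-\Psi_q(w(s))$ satisfies
$$\|\zeta\varphi\|_{L^2}\le C(\varepsilon+\theta)\|\varphi\|_{L^2}\qquad(\varphi\in\mathcal P_{k-d}).$$
Since $\zeta\in\mathcal P_d$, we can apply this to $1,\zeta,\dots,\zeta^{j-1}$. We obtain
$$\|\zeta\|_{L^{2j}}\le C(R\sqrt j+\theta). \tag{14}$$
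By Minkowski's inequality, (14) also holds for the normalized partial trace.

Take $j=\lfloor c_1\delta^2/R^2\rfloor$. If $j=0$, the claim is trivial. Otherwise, for small enough constants, the right side of (14) is at most $\delta/2$. Markov's inequality then bounds the probability by $4^{-j}$. ∎

The case $j=1$ of (14) gives convergence of expected partial traces, so it also recovers [L1, Theorem 9.1].

### Corollary 2

In a balanced model, $|P|\le C\|P(s)\|$. Indeed, if $w=\alpha_1\cdots\alpha_j$ has maximal length in $P$, the $(w,\Omega_{t(w)})$ entry of $P(s)$ is $a_w\prod_i\sqrt{b_{\alpha_i}}$. This bounds the coefficients of highest degree. Subtract those terms and induct on the degree.

Now apply Theorem 1(a), with $c\delta$ in place of $\delta$, to
$$\begin{pmatrix}0&P\\P^*&0\end{pmatrix},$$
rescaled so that its coefficient norms sum to $1$. Before rescaling, the top of its spectrum is $\|P(Y)\|$ at $Y$ and $\|P(s)\|$ at $s$. For the last assertion, take $\delta$ to be a large multiple of $(\log n/n)^{2/3}$. ∎

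### Corollary 3

Theorem 1(b) and Borel–Cantelli show that, almost surely, $\operatorname{sp}P_n(Y)$ lies within $o(1)$ of $\operatorname{sp}P_n(s)$. For the reverse inclusion, we localize approximate eigenvectors on $\mathcal F$ and transfer them to $\mathbb C^n$.

*Localization.* Put $H=P_n(s)$. Let $\lambda\in\operatorname{sp}H$, and fix an integer $j\ge1$. Choose a unit vector $f$ with $\|(H-\lambda)f\|\le1/j$. For $a\in\mathbb Z$, let $\chi_a$ project onto paths whose length lies in $[a,a+j)$. Since $H$ changes length by at most $d$, the commutator $[H,\chi_a]$ vanishes on lengths farther than $d$ from both ends of this interval. Hence
$$\sum_a\|\chi_af\|^2=j,\qquad \sum_a\|(H-\lambda)\chi_af\|^2\le C .$$
Some nonzero $\chi_af$ is therefore an approximate eigenvector with relative error at most $Cj^{-1/2}$.

Factor the paths in its support as $ww'$, with $|w'|=\max(a-d,0)$. On these paths $H$ acts on $w$ and leaves $w'$ unchanged. Selecting a suitable $w'$ gives some $q$ and a unit vector $f'\in\mathbb C^{M_n}\otimes\mathcal F_q$, supported on lengths at most $j+d$, with
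$$\|(H-\lambda)f'\|\le Cj^{-1/2}.$$

*Transfer.* Let $\mathcal F_q^{\le i}$ be the span of the basis paths in $\mathcal F_q$ of length at most $i$. By triangularity, the vectors $w(s)\Omega_q$ indexed by these paths also form a basis of it. Choose a deterministic unit vector $z_n$ supported in $I_q$. Define $J_n:\mathcal F_q^{\le j+2d}\to\mathbb C^n$ on this basis by
$$J_n\,w(s)\Omega_q=w(Y)z_n .$$
By Theorem 1(c) and Borel–Cantelli, almost surely $\langle w(Y)z_n,w'(Y)z_n\rangle\to\langle w(s)\Omega_q,w'(s)\Omega_q\rangle$ for all paths $w,w'$. It follows that
$$J_n^*J_n\to1,\qquad \big(w(Y)J_n-J_nw(s)\big)\big|_{\mathcal F_q^{\le j+d}}\to0\quad(|w|\le d).$$
The domains have fixed finite dimension, so these limits hold in operator norm. They therefore persist after tensoring with coefficients of bounded norm. Testing $P_n(Y)-\lambda$ on $(1\otimes J_n)f'$ gives
$$\operatorname{dist}(\lambda,\operatorname{sp}P_n(Y))\le Cj^{-1/2}+o(1),$$
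uniformly in $\lambda$. Let $n\to\infty$ and then $j\to\infty$. The assertion about norms follows from the $2\times2$ dilation used for Corollary 2. ∎

## 5. Pseudomatrices

For bounded variables in their product-space realization, the other limit theorem of [L1] also holds in norm. Here the estimate is two-sided and has no logarithm.

For $x,y\in[n]$, let $a_{xy}$ be a self-adjoint operator on a separable space $H_{xy}=\mathbb C\xi_{xy}\oplus H_{xy}^\circ$, where $\xi_{xy}$ is a unit vector. Assume $\|a_{xy}\|\le R\le1$ and $\langle\xi_{xy},a_{xy}\xi_{xy}\rangle=0$. Put $\sigma_{xy}=\|a_{xy}\xi_{xy}\|$; these numbers need not be symmetric.

The matricially free product space $\mathcal G$, with one vacuum per index, is the orthogonal sum of lines $\mathbb C\Omega_y$ and spaces
$$H^\circ_{x_1x_2}\otimes H^\circ_{x_2x_3}\otimes\cdots\otimes H^\circ_{x_jy},$$
in which consecutive index pairs are distinct. Such a tensor has head $x_1$, and $\Omega_y$ has head $y$. Let $\mathcal G(x,y)$ be the sum of the summands with head $y$ that do not begin with $H^\circ_{xy}$. The variable $X_{xy}$ acts as $a_{xy}\otimes1$ on
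$$\mathcal G(x,y)\oplus\big(H_{xy}^\circ\otimes\mathcal G(x,y)\big)\cong H_{xy}\otimes\mathcal G(x,y),$$
and as zero on the complement. The blocks of the pseudomatrix are $S_{pq}=\sum_{x\in I_p,\,y\in I_q}X_{xy}$.

Take $m=1$, $\mathcal A=[r]^2$ and $\omega_{pq}=\wp_{pq}+\wp_{pq}^*$.

**Theorem 10.** Suppose $|\sum_{x\in I_p}\sigma_{xy}^2-b_{pq}|\le\theta$ for all $p,q$ and $y\in I_q$. Let $Q$ be a self-adjoint polynomial of degree at most $d$ in $r^2$ self-adjoint variables, with matrix coefficients whose norms sum to at most $1$. Then the Hausdorff distance between $\operatorname{sp}Q(S)$ and $\operatorname{sp}Q(\omega)$ is at most $C(R+\sqrt\theta)$.

*Proof.* Write $X_{xy}=l_{xy}+l_{xy}^*+\nu_{xy}$. Here $l_{xy}f=a_{xy}\xi_{xy}\otimes f$ on $\mathcal G(x,y)$, with $l_{xy}=0$ on the complement, and $\nu_{xy}$ is the compression of $X_{xy}$ to $H^\circ_{xy}\otimes\mathcal G(x,y)$. These last subspaces are mutually orthogonal. Thus any sum of distinct $\nu_{xy}$ has norm at most $R$.

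The operators $L_{pq}=\sum_{x\in I_p,\,y\in I_q}l_{xy}$ have orthogonal ranges. If $D_q$ projects onto the tensors with head in $I_q$, then
$$\|L_{pq}^*L_{pq}-b_{pq}D_q\|\le\rho:=\theta+R^2 .$$
The term $R^2$ accounts for the one summand $\sigma_{yy}^2$ that is absent on tensors beginning with $H_{yy}^\circ$.

If $b_{pq}>\rho$, let $\ell_{pq}$ be $\sqrt{b_{pq}}$ times the polar part of $L_{pq}$, and put $\wp'_{pq}=\wp_{pq}$. Otherwise put $\ell_{pq}=0$ and $\wp'_{pq}=0$. Then
$$\|L_{pq}-\ell_{pq}\|\le\sqrt{2\rho},\qquad \|\wp_{pq}-\wp'_{pq}\|\le\sqrt\rho .$$
Both $\ell$ and $\wp'$ are exact for the weights $b_{pq}\mathbf 1_{b_{pq}>\rho}$, and the adjoints of both kill all the vacuum vectors. By Lemma 4, $Q$ has the same spectrum at $(\ell_{pq}+\ell_{pq}^*)$ as at $(\wp'_{pq}+\wp_{pq}'^*)$. These tuples are within $C\sqrt\rho$ of $S$ and $\omega$, respectively, which proves the theorem. ∎
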